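\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amscd,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\kk}{\mathbf{k}}
\newcommand{\pa}{\partial}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\sign}{\operatorname{sign}}
\newcommand{\Perf}{\operatorname{Perf}}
\newcommand{\Loc}{\operatorname{Loc}}
\newcommand{\Ar}{\operatorname{Ar}}
\newcommand{\ms}{\operatorname{SS}}
\newcommand{\fr}{\mathrm{fr}}
\newcommand{\sHom}{\mathcal{H}om}

\begin{document}
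\title[A signature theorem for Legendrian submanifolds]{A Signature Theorem for Legendrian Submanifolds and Double Points of Exact Lagrangian Immersions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ be an exact Lagrangian immersion of a closed manifold $L$ into $\C^n$, $n=4m-1$, whose Legendrian DGA has a rational augmentation. We show that the associated sheaf has an intersection form whose signature equals the Hirzebruch signature defect $\delta(f)$. It follows that $f$ has at least $\frac12\dim H_\ast(L;\Q)+|\delta(f)|$ double points. This estimate is sharp, and its second term depends on the smooth structure of $L$ and on the regular homotopy class of $f$. For homotopy spheres which bound parallelizable manifolds we determine exactly which regular homotopy classes contain such immersions and, for $n\ge7$, the least number of double points in each. In particular, no exotic $(4m-1)$-sphere has a Lagrangian immersion with a single double point of the same grading as Whitney's.
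\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
A generic exact Lagrangian immersion $f\colon L\to\C^n$ of a closed connected manifold lifts to a Legendrian embedding in $\R^{2n+1}$, and its double points generate the Chekanov--Eliashberg differential graded algebra (DGA) of the lift. Ekholm, Etnyre and Sullivan \cite{EES} defined this DGA over $\Z[H_1(L)]$ when $L$ is spin. We say that $f$ is {\em good} over a ring if $L$ is spin and the DGA has a graded augmentation to that ring. If no ring is mentioned it is $\Q$. It is proved in \cite{EES} that the number $R(f)$ of double points of a good immersion satisfies Arnold's inequality
\begin{equation}\label{eq:old}
R(f)\ge\tfrac12\dim H_\ast(L;\Q).
\end{equation}
This was later explained by a duality theorem \cite{EESa}, and extended to finite-dimensional representations \cite{DRG} and to sheaves \cite{Li}. Some hypothesis is needed: for odd $n\ge3$, every regular homotopy class contains an exact immersion with at most two double points \cite{EEMS}.

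The right hand side of \eqref{eq:old} sees neither the smooth structure of $L$ nor the regular homotopy class of $f$. Ekholm and Smith \cite{ES1,ES2}, building on work of Abouzaid \cite{Ab}, found that double points can see more. They showed that an orientable $L$ immersed with one double point, of grading different from $1$, is a homotopy sphere, and that under a hypothesis on the Gauss map it bounds a parallelizable manifold. In even dimensions $n\ge6$ this makes $L$ the standard sphere. In dimension $4m-1$ it leaves the whole group $bP_{4m}$ of such boundaries, which contains every exotic $7$-sphere. The related restrictions in cotangent bundles in \cite{Ab,AG} also hold only modulo boundaries of parallelizable manifolds. The elements of $bP_{4m}$ are distinguished by a signature.

In this paper we attach a signature to an augmentation and compute it. Let $n=4m-1$. The immersion trivializes $TL\otimes\C$, so an oriented manifold $V$ bounded by $L$ has relative Pontryagin classes. The error in Hirzebruch's formula for $V$ is a rational number $\delta(f)$, the {\em signature defect}, which depends only on the regular homotopy class of $f$. An augmentation gives a sheaf $F$ on $\R^{n+1}$, and the trace gives a symmetric form on $H^{2m}(\R^{n+1};F^\vee\otimes F)$, with signature $\sigma(F)$. Our main result, Theorem \ref{thm:sig}, is that
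\begin{equation}\label{eq:sig}
\sigma(F)=\delta(f).
\end{equation}
As a consequence, every good immersion in dimension $4m-1$ satisfies
\begin{equation}\label{eq:new}
R(f)\ge\tfrac12\dim H_\ast(L;\Q)+|\delta(f)|.
\end{equation}
For each $L$ the new term is unbounded as the regular homotopy class varies. Equality is attained whenever $n\ge7$, $L$ is simply connected with torsion free homology, and the class comes from a null-cobordant framing.

We also show that a good immersion of a homotopy sphere has vanishing Adams $e$-invariant. This gives a complete answer for $\Sigma\in bP_{4m}$, $m\ge2$. Let $\Sigma_M$ be Milnor's generator. A regular homotopy class of Lagrangian immersions of $\Sigma$ contains a good immersion if and only if $\delta=8k$ for an integer $k$ with $\Sigma=k\Sigma_M$, and the least number of double points of a good immersion in that class is
\[
8|k|+1.
\]
Thus the fifteen unoriented homotopy $7$-spheres need exactly $1,9,17,\dots,113$ double points, and a good immersion of the standard $S^7$ which is not regularly homotopic to Whitney's has at least $225$. It also follows that the manifold in the theorem of Ekholm and Smith is the standard sphere in every dimension $4m-1\ge7$, with no hypothesis on the Gauss map. In dimension three we find an analogue of Rokhlin's theorem: a class of immersions of $S^3$ has a good representative if and only if its rotation number is divisible by $48$, and $\sigma(F)$ is then divisible by $16$.

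If $F$ comes from an embedded Lagrangian filling, then \eqref{eq:sig} is what one expects from Hirzebruch's theorem. In general we have only an immersed filling, and $F$ does not extend over it. We show that the obstruction to extending $F$ {\em in algebraic $K$-theory} lies in $K_{n+1}(\Q)$, and that $\sigma-\delta$ is the image of this obstruction under a homomorphism. The group $K_{4m}(\Q)$ is torsion by Borel's theorem, and \eqref{eq:sig} follows.

Several ingredients have earlier sources. The duality behind our form is the sheaf version \cite{Li,KL} of that in \cite{EESa}. The passage from $K$-theory to $L$-theory uses the form on $P^\ast\otimes P$, which appears in the work of Bartels and L\"uck \cite{BL} as the multiplicative hyperbolic form. Our $K$-theory classes are relatives of those of Igusa and Klein \cite{IK}, Dwyer, Weiss and Williams \cite{DWW}, and Beilinson \cite{Be}. For Legendrians with generating functions, algebraic $K$-theory has been used in \cite{ACGK,AIS}.

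The plan of the paper is the following. Section \ref{sec:basic} fixes notation and states the results on sheaves that we quote. In Section \ref{sec:form} we construct the intersection form, and in Section \ref{sec:sig} we prove the signature theorem. Section \ref{sec:rot} treats the $e$-invariant. The results on double points are proved in Section \ref{sec:dbpt}.

\section{Basic notions}\label{sec:basic}
In this section we define the signature defect and recall the sheaf theory of Legendrian submanifolds.

Let $B$ be an oriented real analytic manifold, give $J^1B$ the contact form $dz-y\,dx$, and put $X=B\times\R$. For a Legendrian $\Lambda\subset J^1B$ we write $\Pi\colon\Lambda\to X$ for the front projection and $\pi\colon\Lambda\to B$ for the base projection, which is always assumed proper. The Lagrangian projection gives an isomorphism
\[
\tau\colon T\Lambda\otimes\C\to\pi^\ast TB\otimes\C,
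\]
and hence a stable Gauss map $\Lambda\to U/O$. This map is null-homotopic exactly when $\tau$ is stably homotopic to the complexification of a real isomorphism. By the Gromov--Lees $h$-principle \cite{EM}, any map to $J^1B$ together with such an isomorphism $\tau$ is homotopic to a $C^0$-close Legendrian immersion. This holds with parameters and relative to closed sets, and it suffices to give $\tau$ stably. A generic Legendrian immersion is an embedding.

\subsection{The signature defect}
Let $L$ be closed and oriented, of dimension $n=4m-1$, and let $\tau$ be a stable trivialization of $TL\otimes\C$. Choose a compact oriented $V$ whose boundary consists of $N>0$ copies of $L$. Put $p_i=(-1)^ic_{2i}(TV\otimes\C,\tau)\in H^{4i}(V,\pa V)$ and
\[
\delta(L,\tau)=\frac1N\Bigl(\sign V-\bigl\langle L_m(p_1,\dots,p_m),[V,\pa V]\bigr\rangle\Bigr).
\]
By Hirzebruch's theorem and Novikov additivity this is independent of $V$. We write $\delta(f)$ or $\delta(\Lambda)$ when $\tau$ comes from an immersion $f$ or from a Legendrian $\Lambda\subset J^1\R^n$. The following properties are immediate.
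\begin{itemize}
\item[(D1)] If $\tau$ extends over $V$, then $N\delta=\sign V$.
\item[(D2)] Replacing $\tau$ by its complex conjugate does not change $\delta$.
\item[(D3)] Twisting $\tau$ over a disk by $r\in\pi_n(U)=\Z$ changes $\delta$ by $\pm s_m(2m-1)!\,r$, where $s_m\ne0$ is the coefficient of $p_m$ in $L_m$.
\end{itemize}
By (D3), $\delta$ determines the regular homotopy class of a Lagrangian immersion of an oriented homotopy sphere.

\subsection{Tame Legendrians}
We need both constructibility and cut-off functions. We therefore call a set {\em definable} if it belongs to the analytic-geometric category of $\R_{\rm an,exp}$, see \cite{DM}. There are definable $C^\infty$ cut-off functions, and the theory of constructible sheaves in \cite[Chapter 8]{KS} holds with definable sets in place of subanalytic ones \cite[Section 10]{SV}.

A smooth Legendrian is {\em tame} if it is definable and the local algebra of $\pi$ at each point is finite-dimensional. Then $\pi$ and $\Pi$ have finite fibers. A point of the front is {\em regular} if it has one preimage, at which $\pi$ is a local diffeomorphism. Two sheets of an embedded Legendrian cannot have the same front over an open set. Hence the non-regular points of a tame front have codimension at least two in $X$, and the preimage of the regular points is dense in $\Lambda$.

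\begin{lma}\label{lma:tame}
A Legendrian which is tame outside a compact set can be made tame by a $C^\infty$-small perturbation supported near that set.
\end{lma}
\begin{proof}
The local algebras of $\pi$ are the Milnor algebras of the functions in a local generating family. Germs of infinite Milnor number have infinite codimension, and the Milnor number is upper semicontinuous. So finiteness of the local algebras is an open and dense condition, and we arrange it first.

Cover the compact set by finitely many charts in which $\Lambda$ is given by a generating function $S(x_I,y_J)$ in analytic coordinates. In one chart after another, replace $S$ by $(1-\chi)S+\chi S'$, where $S'$ is a polynomial close to $S$ and $\chi$ is a definable cut-off function. This makes $\Lambda$ definable in the interior of $\{\chi=1\}$ and keeps it definable where it already was.
\end{proof}

\subsection{Sheaves and microsheaves}
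Let $\kk$ be a field. Categories are stable $\infty$-categories and functors are derived. On a manifold, a map of sheaves of such categories, or of sheaves of spectra, is an equivalence if it is one on stalks.

For $V\subset X$ open, let $\cD(V)$ be the category of constructible complexes of $\kk$-vector spaces on $V$, with the duality $F^\vee=\sHom(F,\kk_V)$. Let $\Loc(V)$ be the subcategory of locally constant complexes. Given a tame $\Lambda$, let $\cS(V)\subset\cD(V)$ consist of the $F$ whose microsupport $\ms(F)$ lies in the union of the zero section and
\[
\hat\Lambda=\{(x,z;-\zeta y,\zeta)\colon(x,y,z)\in\Lambda,\ \zeta>0\}.
\]
Let $\mu sh$ be the sheaf of categories on $\Lambda$ of microsheaves with finite-dimensional microstalks. Put $\cM=\Pi_\ast\mu sh$ and let $\mu\colon\cS\to\cM$ be microlocalization. A microsheaf is {\em simple} if its microstalks are one-dimensional. We use the following facts from \cite{KS,Gu}; see \cite{NS} for the $\infty$-categorical setting.
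\begin{itemize}
\item[(S1)] The stalks of $\mu sh$ are equivalent to $\Perf(\kk)$. The sheaf of morphisms from $\mu F$ to $\mu G$ is $\mu hom(F,G)$, and there is Sato's exact triangle
\begin{equation}\label{eq:sato}
F^\vee\otimes G\to\sHom(F,G)\to\Pi_\ast\mu hom(F,G).
\end{equation}
If $\mu F$ is simple, the identity of $F$ identifies $\mu hom(F,F)$ with $\kk_\Lambda$.
\item[(S2)] Let $Y$ be the $2$-connected cover of $U/O$. A lift of the Gauss map to $Y$ amounts to a Maslov potential and a relative spin structure. It determines a simple microsheaf defined over $\Z$, compatibly with restriction to open subsets. If $\operatorname{char}\kk\ne2$ and there is a simple microsheaf, then there is a lift. On a connected $\Lambda$, two simple microsheaves differ by a rank one local system and a shift; shifting corresponds to changing the potential. If $\pi$ is a covering, the tautological lift gives $\mu G$, where $G$ is the direct image on $X$ of the constant sheaf on $\{(p,z)\in\Lambda\times\R\colon z\ge z(p)\}$.
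\item[(S3)] Since $\Pi$ is finite, for each $p\in\Lambda$ there is a complex near $\Pi(p)$ which is simple along the branch of $\Lambda$ through $p$ and has no other non-zero microsupport.
\end{itemize}

\begin{lma}\label{lma:constr}
Let $F$ be a complex on a connected open subset of $X$ with non-zero microsupport in $\hat\Lambda$ and finite-dimensional microstalks. If one stalk of $F$ is finite-dimensional, then $F$ is constructible.
\end{lma}
\begin{proof}
It is weakly constructible by \cite[Theorem 8.4.2]{KS}. Since $\zeta>0$ on $\hat\Lambda$, the stalk at $(x,z)$ equals the stalk at $(x,z+\epsilon)$, a point off the front. Any two points off the front are joined by a path which crosses it finitely often, at regular points. Each crossing changes the stalk by a microstalk.
\end{proof}

\begin{lma}\label{lma:local}
For $u\in X$, the stalk $\cS_u$ has a semiorthogonal decomposition into $\Loc_u=\Perf(\kk)$ and the subcategory of germs $G$ with $G_u=0$. The functor $\mu$ maps the latter equivalently to $\cM_u$. In particular $\cS_u/\Loc_u\simeq\cM_u$.
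\end{lma}
\begin{proof}
Morphisms of germs from the constant sheaf $\kk$ to $G$ are given by $G_u$, which gives the decomposition. If $G_u=0$, the first term of \eqref{eq:sato} has zero stalk at $u$. So $\mu$ is fully faithful on such germs. The category $\cM_u$ is a product of copies of $\Perf(\kk)$ indexed by $\Pi^{-1}(u)$. Take the complex $G$ of (S3) for $p\in\Pi^{-1}(u)$, and replace it by the cone of the map to $G$ from the constant sheaf with value $G_u$. The result is constructible by Lemma \ref{lma:constr}, and it generates the factor of $p$.
\end{proof}

\subsection{Augmentations and sheaves}
A {\em simple sheaf} on a closed Legendrian $\Lambda\subset J^1\R^n$ is a compactly supported complex $F$ on $\R^{n+1}$ whose non-zero microsupport is $\hat\Lambda$ and whose microstalks are one-dimensional. The existence of a simple sheaf is invariant under Legendrian isotopy \cite{GKS}. If $\Lambda$ is tame then $F$ is constructible.

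\begin{thm}[\cite{EL,AE,GPS}]\label{thm:bridge}
If $f$ is good over the field $\kk$, then its Legendrian lift has a simple sheaf over $\kk$.
\end{thm}

Let us recall how the cited results combine. A graded augmentation forces the Maslov class to vanish, since elements of $H_1(L)$ are units. It also defines a one-dimensional module over the DGA with coefficients in chains on the based loop space of $L$. By \cite{EL,AE}, that DGA is quasi-isomorphic to the endomorphism algebra of the linking disk in the Fukaya category stopped at $\Lambda$. By \cite[Theorem 1.1 and Section 6]{GPS}, modules over this algebra are the sheaves microsupported on $\Lambda$ which vanish at infinity, and the underlying complex of a module is the microstalk. Our lower bounds use the DGA only through Theorem \ref{thm:bridge}.

\section{The intersection form of a sheaf}\label{sec:form}
In this section we show that a simple sheaf gives an algebraic null-cobordism of $\Lambda$, and we bound its signature in terms of Reeb chords. The construction is carried out locally and for all sheaves at once, as the proof of the signature theorem requires. In this section and the next, $\kk=\Q$.

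\subsection{Categories with duality}
Let $\cC$ be a $\Q$-linear category with a duality $a\mapsto a^\ast$. A {\em Poincar\'e object} is an object with a non-degenerate symmetric form. We write $L(\cC)$ for the {\em rationalized} $L$-theory spectrum, and $\cC^{[1]}$ for $\cC$ with the duality $a\mapsto a^\ast[1]$. The following facts are in \cite{CDH}; see also \cite{Ra,Sch}.
\begin{itemize}
\item[(L1)] Poincar\'e objects determine points of $\Omega^\infty L(\cC)$, naturally in $\cC$, and cobordisms determine paths. The functor $L$ preserves finite products and filtered colimits, is invariant under idempotent completion, and takes Verdier sequences to fiber sequences. If $\cC$ has a three-term semiorthogonal decomposition whose middle term is preserved by the duality and whose outer terms are exchanged, then the inclusion of the middle term is an $L$-equivalence.
\item[(L2)] The arrow category $\Ar(\cC)$ has the duality $(a\to b)^\ast=(b^\ast\to a^\ast)$, and $L(\Ar(\cC))=0$. Its Poincar\'e objects are the objects $e$ of $\cC$ with a possibly degenerate symmetric form $e\to e^\ast$. The cone is a duality preserving functor $\pa\colon\Ar(\cC)\to\cC^{[1]}$, and $e^\ast\to\pa e$ is a null-cobordism of $\pa e$.
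\item[(L3)] Let $E\colon\cC\to\cC'$ be {\em hermitian}: it is exact and comes with a natural map $\hom(a,b^\ast)\to\hom(Ea,(Eb)^\ast)$ which is equivariant for the interchange of $a$ and $b$. Then $a\mapsto(Ea\to E(a^\ast)^\ast)$ is a duality preserving functor $\cC\to\Ar(\cC')$, natural in $E$.
\end{itemize}
The model for (L2) is $e=C^\ast(V,\pa V)$ with the cup product form. Then $e^\ast\to\pa e$ is the restriction $C^\ast(V)\to C^\ast(\pa V)$, and $\pa e$ carries the Poincar\'e pairing of $\pa V$. This fixes our signs.

For any category $\cC$ put
\[
N(\cC)=\cC^{\rm op}\otimes\cC\otimes\Perf(\Q).
\]
The last factor has no effect if $\cC$ is $\Q$-linear. The category $N(\cC)$ is generated by objects $[F,G]$, with $F,G\in\cC$ and
\begin{equation}\label{eq:N}
\hom([F,G],[F',G'])=\hom(F',F)\otimes\hom(G,G')\otimes\Q.
\end{equation}
Interchange of the factors gives it the duality $[F,G]^\ast=[G,F]$, for which $[F,F]$ is a Poincar\'e object.

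\subsection{The trace form and its boundary}
Let $\Lambda\subset J^1B$ be tame.

\begin{lma}\label{lma:square}
There is a commutative square of presheaves of categories with duality on $X$,
\[
\begin{CD}
N(\cS) @>{H}>> \Ar(\cD)\\
@V{\mu}VV @VV{\pa}V\\
N(\cM) @>{P}>> \cD^{[1]},
\end{CD}
\]
in which $H[F,G]$ is the first arrow of \eqref{eq:sato}.
\end{lma}
\begin{proof}
Put $E[F,G]=F^\vee\otimes G$. For $a=[F,G]$ and $b=[F',G']$ consider
\begin{align*}
\hom(a,b^\ast)&=\hom(G',F)\otimes\hom(G,F')\\
&\to\hom(F^\vee\otimes G',\Q_V)\otimes\hom(F'^\vee\otimes G,\Q_V)\\
&\to\hom(F^\vee\otimes G'\otimes F'^\vee\otimes G,\Q_V)\simeq\hom(Ea\otimes Eb,\Q_V).
\end{align*}
The two arrows are evaluation and tensor product, and they are equivariant for the interchange of $a$ and $b$. The last equivalence transposes $G$ and $G'$. It is coherently equivariant, because this transposition and the interchange of $a$ and $b$ generate a subgroup $\Z_2\times\Z_2$ of the permutations of the four factors. Thus $E$ is hermitian, naturally in $V$. Since $(G^\vee\otimes F)^\vee=\sHom(F,G)$, (L3) gives $H$.

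The functor $\pa H$ kills $[F,G]$ if $F$ or $G$ is locally constant. It therefore factors through the Verdier quotient by these objects, which is $N(\cS/\Loc)$. By Lemma \ref{lma:local}, the map $N(\cS/\Loc)\to N(\cM)$ is an equivalence on stalks. Since $\cD$ is a sheaf, the functor extends uniquely to $N(\cM)$. Both steps are given by universal properties, so they respect the dualities.
\end{proof}

\begin{lma}\label{lma:orient}
Let $M$ be a simple microsheaf on $\Lambda$. Then $P[M,M]=\Pi_\ast\Q_\Lambda$. There is a unique orientation of $\Lambda$ for which the form on $P[M,M]$ is, on each component, a positive multiple of the Poincar\'e pairing.
\end{lma}
\begin{proof}
Locally $M=\mu G$, and (S1) identifies $P[M,M]$ with the sheaf $\Pi_\ast\Q_\Lambda$ in degree zero. These identifications are canonical, so they glue. By (S2), $\Lambda$ is orientable, and an orientation identifies $(\Pi_\ast\Q_\Lambda)^\vee[1]$ with $\Pi_\ast\Q_\Lambda$. The space of bilinear forms is thus the discrete set of endomorphisms of this sheaf. In particular, a symmetric form is determined by its underlying endomorphism $v$.

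Let $c=v(1)$, a locally constant function on $\Lambda$. The section $1$ generates the stalk at each regular point, so $v-c$ vanishes there. A local section of $\Pi_\ast\Q_\Lambda$ which vanishes at all regular points is zero. Hence $v=c$, and $c$ is nowhere zero by non-degeneracy. Reverse the orientation where $c<0$.
\end{proof}

\begin{dfn}
Let $\Lambda\subset J^1\R^n$ be closed and tame, $n=4m-1$, and let $F$ be a simple sheaf. Orient $\Lambda$ by $\mu F$ as in Lemma \ref{lma:orient}. The complex $E=F^\vee\otimes F$ carries the symmetric form $H[F,F]$. The {\em intersection form} of $F$ is the induced pairing
\[
H^{2m}(\R^{n+1};E)\otimes H^{2m}(\R^{n+1};E)\to H^{n+1}_c(\R^{n+1};\Q)=\Q,
\]
and $\sigma(F)$ is its signature.
\end{dfn}

Thus $\Gamma(E^\vee)\to C^\ast(\Lambda)$ is an algebraic null-cobordism of $\Lambda$ with signature $\sigma(F)$.

\subsection{The signature and Reeb chords}
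The first half of the next proof is the Morse inequality of \cite{Li}.

\begin{lma}\label{lma:count}
Suppose that $\Lambda$ has $R$ Reeb chords, all non-degenerate and with endpoints over regular points of the front. Then
\[
R\ge\tfrac12\dim H^\ast(\Lambda;\Q)+|\sigma(F)|.
\]
\end{lma}
\begin{proof}
On $\R^n\times\R^2$ let $q_i(x,z_1,z_2)=(x,z_i)$, $G=q_1^\ast F^\vee\otimes q_2^\ast F$ and $h=z_2-z_1$. The two factors of $G$ are mutually non-characteristic, so $\ms(G)$ lies in the sum of their microsupports. Hence $-dh$ never lies in $\ms(G)$, and in $\{h>0\}$ the covector $dh$ lies in $\ms(G)$ only at Reeb chords.

The microlocal Morse lemma \cite[Section 5.4]{KS} for $-h$ gives $\Gamma(G)=0$ and $\Gamma(\{h\ge0\};G)=0$. Since $G$ restricts to $E$ on $\{h=0\}$, Mayer--Vietoris gives $\Gamma(E)\simeq\Gamma(\{h\le0\};G)$. As $c$ increases from $0$ to $\infty$, the complex $\Gamma(\{h\le c\};G)$ changes only by the local Morse groups at the chords, and it ends at zero.

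Consider a chord between sheets $z=g_1$ and $z=g_2$. Up to a shift, and up to terms with a constant factor which do not contribute, $G$ is the constant sheaf on $\{z_1>g_1,\ z_2\ge g_2\}$. We have $h=(z_2-g_2)+(g_1-z_1)+(g_2-g_1)$, and $g_2-g_1$ is Morse. By the K\"unneth formula the local Morse group is one-dimensional. Therefore $\dim H^\ast(E)\le R$.

Let $\rho$ be the rank of $H^\ast(E)\to H^\ast(E^\vee)$. These spaces are dual to each other, so \eqref{eq:sato} gives $\dim H^\ast(\Lambda)=2\dim H^\ast(E)-2\rho$. In degree $2m$ the map is the adjoint of the intersection form, so $\rho\ge|\sigma(F)|$.
\end{proof}

\section{The signature theorem}\label{sec:sig}
This section is devoted to the following result.

\begin{thm}\label{thm:sig}
Let $n=4m-1$, let $\Lambda\subset J^1\R^n$ be a closed connected tame Legendrian, and let $F$ be a simple sheaf on it over $\Q$. Then $\sigma(F)=\delta(\Lambda)$.
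\end{thm}

We first compare $K$-theory and $L$-theory locally on $X$. We then prove the theorem for Legendrians which bound, and finally reduce the general case to that one.

\subsection{Sheaves of spectra}
Let $K$ denote connective algebraic $K$-theory. For a tame Legendrian in $J^1B$, let $\cK_\cS$ and $\cK_\cM$ be the sheaves of spectra on $X$ associated with $V\mapsto K(\cS(V))$ and $V\mapsto K(\cM(V))$. Let $\cK$ be the constant sheaf with value $K(\kk)$.

\begin{lma}\label{lma:K}
For any field $\kk$ there is a cofiber sequence $\cK_\cS\to\cK_\cM\to\Sigma\cK$.
\end{lma}
\begin{proof}
The composite $\Perf(\kk)\to\cS\to\cM$ is zero. Since $K$ commutes with filtered colimits, Lemma \ref{lma:local} and the additivity theorem show that $\cK\to\cK_\cS\to\cK_\cM$ is a cofiber sequence on stalks.
\end{proof}

\begin{lma}\label{lma:Phi}
There is a natural map of spectra $\Phi\colon K(\cC)\to L(N(\cC))$ which takes the point defined by an object $F$ to the point defined by $[F,F]$, naturally in $\cC$ and $F$.
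\end{lma}
\begin{proof}
The functor $LN$ preserves filtered colimits and inverts Morita equivalences. We check that it is additive. Let $\cC$ have a semiorthogonal decomposition into $\cC_1$ and $\cC_2$, with $\hom(\cC_2,\cC_1)=0$. Let $N_{ij}\subset N(\cC)$ be generated by the $[F,G]$ with $F\in\cC_i$ and $G\in\cC_j$. By \eqref{eq:N}, $\hom(N_{ij},N_{i'j'})=0$ unless $i'\le i$ and $j\le j'$. So $N(\cC)$ has a semiorthogonal decomposition with terms
\[
N_{21},\qquad N_{11}\times N_{22},\qquad N_{12}.
\]
The duality exchanges the outer terms. By (L1), $LN(\cC)\simeq LN(\cC_1)\oplus LN(\cC_2)$.

By the universal property of $K$-theory \cite[Theorem 10.3]{BGT}, natural maps from $K$ to an additive invariant correspond to points of its value on finite spectra. Let $\Phi$ correspond to $[\mathbb S,\mathbb S]$, where $\mathbb S$ is the sphere spectrum. The functor which takes $\cC$ to its space of objects is corepresented by the category of finite spectra, so the last assertion follows from the Yoneda lemma.
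\end{proof}

For $Z\subset X$ compact, let $\cD(Z)$ be the colimit of $\cD(V)$ over the open sets $V\supset Z$.

\begin{lma}\label{lma:L}
There is a sheaf of spectra $\cL$ on $X$ whose sections over a compact set $Z$ are $L(\cD(Z)^{[1]})$. For $Z'\subset Z$, the fiber of $\cL(Z)\to\cL(Z')$ is the $L$-theory of the kernel of $\cD(Z)^{[1]}\to\cD(Z')^{[1]}$.
\end{lma}
\begin{proof}
The restriction $\cD(Z)\to\cD(Z')$ is a Verdier quotient. Indeed, a germ along $Z'$ may be cut off to a small definable neighborhood and extended by zero, so the functor is essentially surjective. Moreover
\[
\hom_{\cD(Z')}(G,G')=\operatorname*{colim}_V\hom_{\cD(Z)}(G_V,G'),
\]
where $V$ runs over the definable open neighborhoods of $Z'$, and the cone of $G_V\to G$ lies in the kernel. So (L1) gives the second statement.

Since $\cD$ is a sheaf, the functors $\cD(Z_1\cup Z_2)\to\cD(Z_1)$ and $\cD(Z_2)\to\cD(Z_1\cap Z_2)$ have the same kernel. Hence $Z\mapsto L(\cD(Z)^{[1]})$ has the Mayer--Vietoris property. It vanishes on the empty set, and its value on $Z$ is the colimit of its values on compact neighborhoods of $Z$. These three properties characterize sheaves \cite[Theorem 7.3.4.9]{Lu}.
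\end{proof}

\subsection{Legendrians which bound}
Let $\Lambda'\subset J^1\R^n$ be closed and tame, possibly disconnected, with a simple sheaf $F'$. Let $s$ be the last coordinate on $\R^n\times\R$. We say that $(\Lambda',F')$ {\em bounds} $(W,M)$ if the following hold.
\begin{itemize}
\item $W\subset J^1(\R^n\times\R)$ is a tame Legendrian which agrees with $\Lambda'\times\R$ over $\{s<1\}$, and $W_+=W\cap\{s\ge0\}$ is compact.
\item $M$ is a simple microsheaf on $W$ which is isomorphic over $\{s<1\}$ to the microlocalization of the pull-back of $F'$.
\end{itemize}
The orientations given by $M$ and by $F'$ are compatible on the cylindrical part. So, up to a universal sign, $M$ orients $W_+$ in such a way that $\pa W_+=\Lambda'$, and we use this orientation. Note that $W$ may have Reeb chords and need not carry a sheaf.

\begin{lma}\label{lma:key}
If $n=4m-1$ and $(\Lambda',F')$ bounds $(W,M)$, then $\sigma(F')=\sign W_+$.
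\end{lma}
\begin{proof}
We work with the Legendrian $W$, so that $X=\R^{n+2}$. Lemmas \ref{lma:square}, \ref{lma:Phi} and \ref{lma:L} give a map $\cK_\cM\to\cL$. Its restriction to $\cK_\cS$ has a preferred null-homotopy, because $L(\Ar(\cD(V)))=0$ for all $V$. By Lemma \ref{lma:K} this gives a factorization
\begin{equation}\label{eq:factor}
\cK_\cM\to\Sigma\cK\to\cL.
\end{equation}

Let $Z$ be a large cube in $X$ with one face in $\{s=-1\}$. Near $\pa Z$ we have $M=\mu G$, where $G$ is the pull-back of $F'$ near that face and is zero elsewhere. The pair $(M,G)$ defines a point of
\[
\cK_\cM(Z)\times_{\cK_\cM(\pa Z)}\cK_\cS(\pa Z).
\]
Under the first map of \eqref{eq:factor} it gives a section of $\Sigma\cK$ over $Z$ trivialized over $\pa Z$, that is, a class
\[
\alpha\in\pi_{n+2}(\Sigma K(\Q))=K_{4m}(\Q).
\]
The second map takes $\alpha$ to a class $\beta$ in $\pi_0$ of the fiber of $\cL(Z)\to\cL(\pa Z)$. This is a rational vector space, and $K_{4m}(\Q)$ is torsion \cite{Bo}. Hence $\beta=0$.

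We now compute $\beta$ in a second way. By Lemma \ref{lma:L} it lies in the $L$-group of complexes with compact support in the interior of $Z$. Global sections take Poincar\'e objects of that category to $4m$-dimensional Poincar\'e complexes, so $\beta$ has a signature.

Let $E=F'^\vee\otimes F'$, and let $A$ be the pull-back of $E^\vee$ to $X$. By Lemma \ref{lma:Phi}, $\beta$ is represented by the Poincar\'e object $Q=P[M,M]=\Pi_\ast\Q_W$ together with the null-cobordism near $\pa Z$ given by $H[G,G]$. This null-cobordism is the map $A\to Q$, which is defined over all of $\{s<1\}$. Its extension by zero $A_{\{s<0\}}\to Q$ is an isotropic morphism on $X$. Let $Q'$ be the result of algebraic surgery on this morphism. The trace of the surgery is a cobordism from $Q$ to $Q'$ which restricts near $\pa Z$ to the given null-cobordism. Thus $Q'$ represents $\beta$.

The complex $Q'$ is zero for $s<0$, equals $Q$ for $s>0$, and restricts to $E^\vee$ on $\{s=0\}$. More precisely, it is the fiber product of $Q_{\{s\ge0\}}$ and $E^\vee$ over $\pa E=Q_{\{s=0\}}$. Therefore $\Gamma(Q')$ is the union of the two null-cobordisms
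\[
C^\ast(W_+)\to C^\ast(\Lambda')\leftarrow\Gamma(E^\vee)
\]
along their common boundary. By Lemma \ref{lma:orient} the first has signature $\sign W_+$. The second has signature $\sigma(F')$. By Novikov additivity the signature of $\beta$ is $\pm(\sign W_+-\sigma(F'))$.
\end{proof}

\subsection{Mirror images}
A Legendrian need not bound, even rationally. We remedy this by adding its mirror image. Let $\bar\Lambda$ be the image of $\Lambda$ under $(x,y,z)\mapsto(x,-y,-z)$, and let $\iota(x,z)=(x,-z)$. The trivialization $\tau$ of $\bar\Lambda$ is conjugate to that of $\Lambda$, and $\iota^\ast F^\vee$ is a simple sheaf on $\bar\Lambda$.

\begin{lma}\label{lma:bound}
Let $(\Lambda,F)$ be as in Theorem \ref{thm:sig}. There are $N>0$ and a shift $\bar F$ of $\iota^\ast F^\vee$ such that a union of $N$ distant copies of $(\Lambda,F)$ and $N$ of $(\bar\Lambda,\bar F)$ bounds a pair $(W,M)$. Moreover, the reflection $\Lambda\to\bar\Lambda$ preserves the orientations given by $F$ and $\bar F$.
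\end{lma}
\begin{proof}
By (S2), the microsheaf on $\Lambda\times\R$ defined by $F$ is given by a lift of the Gauss map to $Y$ and a local system $\ell\colon\pi_1(\Lambda)\to\Q^\times$. The lift orients $\Lambda$, and a shift reverses this orientation. The same holds for $\bar F$, with a local system $\bar\ell$. Choose the shift so that the reflection preserves the orientations given by the lifts. Duality preserves microsheaves defined over $\Z$, and two of these differ only by signs and a shift. Hence $|\bar\ell|=|\ell|^{-1}$.

Let $\Gamma\subset\Q^\times$ be generated by the values of $\ell$ and $\bar\ell$. Consider the cobordism group of $n$-manifolds with a map to $Y\times B\Gamma$ which lifts the stable tangent bundle through $Y\to U/O\to BO$. Rationally it is $H_n(Y\times B\Gamma;\Q)$. The ring $H^\ast(Y\times B\Gamma;\Q)$ is an exterior algebra on classes of degrees $5,9,13,\dots$ from $U/O$ and classes of degree $1$ from $\Gamma$. Complex conjugation changes the sign of the former, and passing from $\ell$ to $\bar\ell$ changes the sign of the latter. All generators have degree $1$ modulo $4$, so a monomial of degree $4m-1$ has an odd number of factors. Thus all rational characteristic numbers of $\Lambda\sqcup\bar\Lambda$ vanish.

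It follows that some multiple of $\Lambda\sqcup\bar\Lambda$ bounds a connected manifold over which $\tau$, the lift and the local system extend. Attach a cylindrical end. The relative $C^0$-dense $h$-principle, general position and Lemma \ref{lma:tame} realize the result as a tame Legendrian $W$ of the required form, and (S2) gives $M$. Since $W$ is connected, the orientation given by $M$ agrees with that given by the lift up to one overall sign. This proves the last statement.
\end{proof}

\begin{proof}[Completion of the proof of Theorem \ref{thm:sig}]
The reflection identifies $\bar F^\vee\otimes\bar F$ with $F^\vee\otimes F$, and it identifies the intersection forms up to a sign. The same sign relates the two orientations of $\Lambda$, so by Lemma \ref{lma:bound} it is $+1$. Hence $\sigma(\bar F)=\sigma(F)$. By (D2), $\delta(\bar\Lambda)=\delta(\Lambda)$. Since $W$ is Legendrian, $\tau$ extends over $W_+$. Lemma \ref{lma:key} and (D1) now give
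\[
2N\sigma(F)=\sign W_+=2N\delta(\Lambda).\qedhere
\]
\end{proof}

\section{Rotation classes of Legendrian spheres}\label{sec:rot}
In this section we use Lemma \ref{lma:K} once more, now to obstruct the existence of simple sheaves.

Let $n=4m-1$ and let $j_m=24,240,504,\dots$ be the order of the image of $J\colon\pi_n(O)\to\pi_n^s$. The real Adams invariant $e\colon\pi_n^s\to\Z/j_m$ restricts to an isomorphism on this image \cite{Ad,Q1}. Quillen \cite{Q2} showed that $e$, regarded as a map to $\Q/\Z$, factors through the unit map $\pi_n^s\to K_n(\Q)$.

\begin{thm}\label{thm:e}
Let $\Sigma\subset J^1\R^n$, $n=4m-1$, be a Legendrian homotopy sphere with a simple sheaf over $\Q$. Then $\tau$ is the complexification of a stable framing $\fr$ of $\Sigma$, and $e[\Sigma,\fr]=0$.
\end{thm}

The theorem rests on the following lemma, which holds over any field.

\begin{lma}\label{lma:unit}
Let $\Sigma\subset J^1\R^n$, $n\ge3$, be a Legendrian homotopy sphere with a simple sheaf over $\kk$. Let $\Sigma'$ be $\Sigma$ or $\Sigma\#\Sigma$, and let $\fr$ be a stable framing of $\Sigma'$ whose complexification is $\tau$ or $\tau\#\tau$, respectively. Then $[\Sigma',\fr]\in\pi_n^s$ maps to zero in $K_n(\kk)$.
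\end{lma}
\begin{proof}
We may assume that $\Sigma$ is tame. We shall join it by a cobordism to a finite covering, for which the class can be read off.

Regard $[\Sigma',\fr]$ as a map from $S^n$ to the degree $d$ component of $QS^0$. By the Barratt--Priddy--Quillen theorem \cite{BP}, for large $d$ the map from the classifying space $BS_d$ of the symmetric group to this component is an isomorphism on $n$-dimensional framed bordism. So our map extends over a framed cobordism $B$ from $S^n$ to a manifold $B_1$ on which it factors through $BS_d$. Let $\tilde B_1\to B_1$ be the associated $d$-fold covering. The Pontryagin--Thom construction gives a compact manifold $W_1$, a map $\pi\colon W_1\to B$ and a stable isomorphism $TW_1\cong\pi^\ast TB$. Over $B_1$ this is the covering. Over $S^n$ it consists of $d$ copies of $S^n$ and of $(\Sigma',\fr)$, mapped into $\R^n\subset S^n$. In particular
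\begin{equation}\label{eq:cover}
[\tilde B_1]=[\Sigma',\fr]\in\pi_n^s.
\end{equation}

If $\Sigma'=\Sigma$ let $W=W_1$. Otherwise let $W$ be obtained by attaching to $\Sigma'$ the $n$-handle which splits it into two copies of $\Sigma$. The complexified isomorphism extends over $W$ and restricts to $\tau$ on each copy. The resulting Gauss map is trivialized on $W_1$, so it lifts to $Y$ there. The lift extends over the handle since $n\ge3$.

Embed $\tilde B_1$ in $J^1B_1$ as the $1$-jet of a generic analytic function, and the $d$ copies of $S^n$ as $1$-jets of distinct large constants. Attach open collars to $B$ and $W$. By the $h$-principle and Lemma \ref{lma:tame}, $W$ is realized as a tame Legendrian which is cylindrical over these ends. The lift gives a simple microsheaf $M$ on it.

Over each end $M=\mu G$ for a sheaf $G$ which vanishes for $z\ll0$. Over $B_1$ this is the last statement of (S2), and for $z\gg0$ the sheaf $G$ is the permutation local system of the covering. Over $S^n$ it holds because $\Sigma$ is simply connected, so that its simple microsheaf is unique up to shift. There $G$ is constant of rank $d$ for $z\gg0$.

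Let $Z=B\times[-a,a]$ and $Z_0=B\times\{\pm a\}$, with $a$ large. The sheaf $\cK_\cM$ vanishes near $Z_0$. By Lemma \ref{lma:K}, $M$ therefore defines a section of $\Sigma\cK$ over $Z$ trivialized over $Z_0$, that is, a class
\[
\gamma\in[B,\Omega^\infty K(\kk)].
\]
Over each boundary component, $G$ lifts $M$ to $\cK_\cS$. So there $\gamma$ is the coboundary of the class of $G|_{Z_0}$, and up to sign it is the class of the local system $G|_{z=a}$.

Evaluate $\gamma$ on the stable homotopy fundamental classes of the two framed boundary components. The results in $K_n(\kk)$ agree, because $B$ is a framed cobordism. On $S^n$ the class $\gamma$ is constant and the framing bounds, so the result is zero. On $B_1$ the class is $\pm$ the composite $B_1\to BS_d\to QS^0\to\Omega^\infty K(\kk)$, so the result is $\pm$ the image of $[\tilde B_1]$. Now use \eqref{eq:cover}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:e}]
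Choose a stable framing $\fr_0$ of $\Sigma$, which exists by \cite{KM}. Then $\tau$ differs from its complexification by some $r\in\pi_n(U)=\Z$. The map $\pi_n(O)\to\pi_n(U)$ is onto if $m$ is even, and is multiplication by $2$ if $m$ is odd.

In the odd case, let $\theta$ be the generator of $\pi_n(O)$ which maps to $2$. Then $\tau\#\tau$ is the complexification of $\fr_0\#\fr_0$ twisted by $r\theta$. Lemma \ref{lma:unit} and Quillen's theorem give
\[
2e[\Sigma,\fr_0]+r\,e(J\theta)=0\in\Z/j_m.
\]
Since $e(J\theta)$ is a generator and $j_m$ is even, $r$ is even. So in both cases $\tau$ is the complexification of a framing $\fr$. Lemma \ref{lma:unit}, now with $\Sigma'=\Sigma$, gives $e[\Sigma,\fr]=0$.
\end{proof}

\section{Double points of exact Lagrangian immersions}\label{sec:dbpt}
We now prove the estimate \eqref{eq:new}, show that it is sharp, and apply it to homotopy spheres.

\subsection{The double point estimate}

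\begin{thm}\label{thm:est}
Let $L$ be a closed connected manifold of dimension $n=4m-1$, and let $f\colon L\to\C^n$ be a self-transverse exact Lagrangian immersion. Suppose that $f$ is good, or more generally that its Legendrian lift is embedded and has a simple sheaf over $\Q$. Then $\delta(f)$ is an integer and
\[
R(f)\ge\tfrac12\dim H_\ast(L;\Q)+|\delta(f)|.
\]
\end{thm}
\begin{proof}
By Theorem \ref{thm:bridge} there is a simple sheaf. A small perturbation moves the endpoints of the Reeb chords to regular points of the front, and a still smaller one makes the Legendrian tame. These change neither $R(f)$, nor $\delta(f)$, nor the existence of a simple sheaf. Apply Lemma \ref{lma:count} and Theorem \ref{thm:sig}.
\end{proof}

\subsection{Sharpness}
We use the Legendrian ambient surgery of Dimitroglou Rizell \cite{DR}. Its input is a framed $(j-1)$-sphere in a Legendrian $\Lambda\subset J^1\R^n$ and a {\em surgery disk}. This is an embedded isotropic $j$-disk which meets $\Lambda$ only along that sphere, with a Lagrangian frame of its symplectic normal bundle compatible with the framing. The output is a Legendrian embedding of the surgered manifold, and an exact Lagrangian cobordism to it from $\Lambda$ which is diffeomorphic to the trace of the surgery. If $j<n$ and the disk is generic, the surgery adds exactly one Reeb chord, of grading $n-j$.

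\begin{lma}\label{lma:handles}
Let $V$ be a framed $(n+1)$-manifold built from one $0$-handle and handles of indices $2\le j<n$. Then $\pa V$ has an exact Lagrangian immersion in $\C^n$ with one double point of grading $n-j$ for each handle of index $j$, including $j=0$, and with no others. Its trivialization $\tau$ is the complexified framing, and its Legendrian lift has an exact filling diffeomorphic to $V$.
\end{lma}
\begin{proof}
Start with the Whitney sphere and its filling disk, and attach one handle at a time. Near its boundary, a surgery disk is determined by the framed attaching sphere. The formal data needed to extend it are a null-homotopy of a map $S^{j-1}\to U(n)$. This is in the stable range, so such null-homotopies correspond to stable extensions of $\tau$ over the handle. We use the extension given by the framing of $V$. The $h$-principle for isotropic immersions \cite{EM} realizes these data. Since $j<n$, a generic such disk is embedded and its interior misses the Legendrian.
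\end{proof}

\begin{thm}\label{thm:sharp}
Let $L$ be a closed simply connected manifold of dimension $n=4m-1\ge7$ with torsion free homology. Let $\tau$ be the complexification of a null-cobordant stable framing. Then the least number of double points of a good immersion in the class of $\tau$ is
\[
\tfrac12\dim H_\ast(L;\Q)+|\delta(L,\tau)|.
\]
It is attained by an immersion which is good over $\Z$.
\end{thm}
\begin{proof}
Theorem \ref{thm:est} gives the lower bound. Let $V$ be a framed null-cobordism of $L$, so that $\sign V=\delta$. By framed surgery \cite{KM} we may assume that $V$ is $(2m-1)$-connected. Duality shows that $H_\ast(V)$ is torsion free, that $H_j(V)\cong H_j(L)$ for $2m<j<n$, and that $H_j(V)=0$ for $j\ge n$. The intersection form on $H_{2m}(V)$ is even, with radical $H_{2m}(L)$ and cokernel $H_{2m-1}(L)$. The cokernel is torsion free, so the form is the sum of its radical and a unimodular form. As long as the latter is indefinite it has a hyperbolic summand, which can be removed by framed surgery \cite[Section 7]{KM}. So we may assume that it has rank $|\delta|$. Then
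\[
\operatorname{rank}H_\ast(V)=\tfrac12\dim H_\ast(L;\Q)+|\delta|.
\]
By Smale's theorem \cite{Sm}, $V$ has a handle decomposition with exactly this number of handles. Since $H_{n-1}(L)=0$, their indices are $0$ or lie between $2m$ and $n-2$. Apply Lemma \ref{lma:handles}. All double points have grading at least $2$, so the differential has no constant terms, and the map which kills all generators is an augmentation.
\end{proof}

\subsection{Homotopy spheres}
Let $m\ge2$. By \cite{KM}, the group $bP_{4m}$ is cyclic, generated by the boundary $\Sigma_M$ of the $E_8$-plumbing. If a homotopy sphere $\Sigma$ bounds a parallelizable manifold $V$, then $\sign V=8k$ for an integer $k$, and $\Sigma=k\Sigma_M$.

\begin{thm}\label{thm:spheres}
Let $\Sigma\in bP_{4m}$, $m\ge2$. A regular homotopy class of Lagrangian immersions $\Sigma\to\C^{4m-1}$ contains a good immersion if and only if $\delta=8k$ for an integer $k$ with $\Sigma=k\Sigma_M$. In that case the least number of double points of a good immersion in the class is $8|k|+1$.
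\end{thm}
\begin{proof}
Suppose that the class contains a good immersion. By Theorems \ref{thm:bridge} and \ref{thm:e}, $\tau$ comes from a framing with $e[\Sigma,\fr]=0$. Since $\Sigma\in bP_{4m}$, the class $[\Sigma,\fr]$ lies in the image of $J$, and so it is zero. If $V$ is a framed null-cobordism, then $\delta=\sign V=8k$ and $\Sigma=k\Sigma_M$.

Conversely, let $\Sigma=k\Sigma_M$. It bounds a boundary sum of $|k|$ plumbings, with signature $8k$. The induced framing has $\delta=8k$, and by (D3) only one regular homotopy class has this value of $\delta$. Theorem \ref{thm:sharp} applies to that class.
\end{proof}

The numbers for $n=7$ in the introduction follow, since $bP_8=\Z/28$.

\begin{cor}\label{cor:one}
Let $L$ be closed and orientable, of dimension $n=4m-1\ge7$. Let $f\colon L\to\C^n$ be an exact Lagrangian immersion with exactly one transverse double point, of grading different from $1$. Then $L$ is diffeomorphic to $S^n$, and $f$ is regularly homotopic to the Whitney immersion through Lagrangian immersions.
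\end{cor}
\begin{proof}
By \cite{ES2}, $L$ is a homotopy sphere, and it lies in $bP_{4m}$ provided that its stable Gauss map is homotopic to that of the Whitney immersion, that is, null-homotopic. The hypothesis on the grading excludes a constant term in the differential, so $f$ is good. By Theorem \ref{thm:e} the Gauss map is null-homotopic. Theorem \ref{thm:spheres} now gives $k=0$. Hence $L$ is standard and $\delta(f)=0$, and (D3) gives the last statement.
\end{proof}

In dimension three, let $r\in\pi_3(U)=\Z$ be the rotation number of a Lagrangian immersion of $S^3$, measured relative to the Whitney immersion. By (D3), $|\delta|=|r|/3$.

\begin{cor}\label{cor:three}
There is a good immersion $S^3\to\C^3$ with rotation number $r$ if and only if $48$ divides $r$. If $r=48q$, the least number of double points of such an immersion lies between $16|q|+1$ and $22|q|+1$.
\end{cor}
\begin{proof}
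For a good immersion, Theorem \ref{thm:e} shows that $r$ is even and that $r/2$ is divisible by $j_1=24$. Theorem \ref{thm:est} gives the lower bound.

A punctured $K3$ surface is parallelizable, has signature $-16$, and is built from a $0$-handle and twenty-two $2$-handles. Apply Lemma \ref{lma:handles} to a boundary sum of $|q|$ copies, with either orientation. This realizes $r=\pm48q$ with $22|q|+1$ double points. The filling is spin and simply connected, so it induces a graded augmentation over $\Z$, see \cite{Ka}.
\end{proof}

\begin{rmk}
The orientations of \cite{EES} are essential to our argument, since an augmentation over $\Z_2$ has no signature. We do not claim \eqref{eq:new} for immersions which are good only over $\Z_2$. Nor does the argument address Kervaire spheres in dimensions $4m+1$, which would require a quadratic refinement of the intersection form.
\end{rmk}

\end{document}
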